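\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand\dd{\,\mathrm d}
\newcommand\de{\delta}
\newcommand\eps{\varepsilon}
\newcommand\ga{\gamma}
\newcommand\Ga{\Gamma}
\newcommand\ka{\kappa}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\si{\sigma}
\renewcommand\phi{\varphi}
\newcommand\mbb{\mathbb}
\newcommand\mbf{\mathbf}
\newcommand\mc{\mathcal}
\newcommand\ee{\mathrm e}
\newcommand\ii{\mathrm i}
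\newcommand\Tr{\operatorname{Tr}}
\renewcommand\Re{\operatorname{Re}}

\begin{document}

\title[Maximal Rigidity of Random Schr\"odinger Operators]{Maximal Rigidity of Random Schr\"odinger Operators in Dimension Two and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spectrum of $-\Delta+V+\xi$ on a generic flat torus of any dimension $d\geq2$ is maximally rigid, where $\xi$ is a stationary Gaussian noise whose spectral density decays like a large enough power. That is, the eigenvalues outside a bounded set determine the exact positions of those inside. In fact, almost surely, the spectrum with finitely many eigenvalues removed determines the potential $V+\xi$ up to translation and reflection, among all potentials of the same Sobolev class. The same holds for a residual set of smooth potentials. This gives generic uniqueness in the inverse spectral problem of Eskin, Ralston and Trubowitz. The proof combines the trace of the semigroup at complex times with the use of atypically large high-frequency Fourier coefficients as probes of the low frequencies.
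\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the eigenvalue point process of the random Schr\"odinger operator
\begin{align}
\label{Equation: Operator}
H=-\Delta+V+\xi
\end{align}
on a flat torus $\mbb T=\mbb R^d/\Ga$ of dimension $d\geq2$. Here $V$ is deterministic and $\xi$ is a stationary Gaussian noise. Precise assumptions are given in Section \ref{Section: Setup}.

Suppose that the eigenvalues in a bounded set $B\subset\mbb R$ are hidden and all the others are observed. The problem of spatial conditioning is to describe the conditional law of the hidden eigenvalues. The spectrum is called number rigid if their number is determined by the observation, and maximally rigid if their positions are determined as well. Gaudreau Lamarre, Ghosal, Li and Liao \cite{GGLL} proved number rigidity for the stochastic Airy operator, as part of a program on general random Schr\"odinger operators begun in \cite{GGL}. Two questions recur in that program. The first is what happens to continuous operators in dimension $d\geq2$ \cite[Section 1.4]{GGL}. The second is what the observation determines besides the number of hidden points (\cite[Section 1.4]{GGL} and \cite[Problem 1.3]{GGLL}).

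We answer both questions for \eqref{Equation: Operator} when the torus is generic and the noise is regular enough. The conditional law is a point mass. Moreover, the observed eigenvalues determine the realization of $V+\xi$ itself, up to the isometries $x\mapsto x_0\pm x$ of the torus; see Theorem \ref{Theorem: Main}. Since isometries preserve the spectrum, nothing more could be determined.

This is also a statement about a classical inverse problem. On the circle, a typical potential lies on an infinite-dimensional torus of isospectral potentials \cite{MT}. Since the work of Eskin, Ralston and Trubowitz \cite{ERT1,ERT2}, it has been expected that in higher dimensions a typical periodic potential is determined by its spectrum. On the tori considered by these authors, Theorem \ref{Theorem: Main} confirms this in the sense of Gaussian measure, and Theorem \ref{Theorem: Residual} confirms it in the sense of Baire category in $C^\infty(\mbb T)$.

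\subsection{Previous Results}

Number rigidity and tolerance were introduced by Ghosh and Peres \cite{GP}; see also \cite{HS}. Higher orders of rigidity were studied in \cite{GK}. Maximal rigidity is known for stealthy hyperuniform processes \cite{GL} and for the zeros of certain Gaussian entire functions \cite{KN}.

For random Schr\"odinger operators, number rigidity was proved for the stochastic Airy operator in \cite{B,GGLL}, for its multivariate version in \cite{G1}, for other one-dimensional operators in \cite{Dj,GGL}, and for operators on graphs in \cite{GGL2}. In \cite{G2}, parameters of the stochastic Airy operator are recovered from one sample of its spectrum. The method of \cite{GGLL,GGL} requires that the fluctuations of $\Tr[\ee^{-tH}]$ vanish or decorrelate as $t\to0$. For \eqref{Equation: Operator}, the leading fluctuation is a constant times $t^{1-d/2}\int_{\mbb T}\xi$, which does neither when $d\geq2$.

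On the side of inverse spectral theory, our assumption on the lattice comes from \cite{ERT1}. It is shown there that the periodic spectrum of an analytic potential determines its Floquet spectrum, as well as the spectra of its averages over subtori. Further invariants, and rigidity results for special classes of analytic potentials, were obtained in \cite{ERT2}. The closest results to ours that we know of are due to Waters \cite{W} for $d=2$ and Veliev \cite{V} for $d=3$. They construct dense families of special potentials that are determined by the whole Floquet spectrum. We refer to \cite{K} for a survey. We are not aware of an earlier uniqueness theorem that holds almost surely, or of one that holds for generic smooth potentials given only the periodic spectrum.

Several of our ingredients are borrowed. Reading closed geodesics from the heat trace at complex times goes back to Colin de Verdi\`ere \cite{CdV}. The invariants in Section \ref{Section: Step 2} are versions of those in \cite{ERT1,ERT2,V}; we derive them again because we need them at finite regularity and with eigenvalues missing. Recovering phases from the cosines of triple products is a familiar idea in crystallography \cite{H}. The main new ingredient is the probing argument of Section \ref{Section: Step 3}, which isolates individual triple products from invariants that are infinite sums of them.

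\subsection{Open Problems}

Our main theorem does not cover tori with additional symmetries, nor very rough or very smooth Gaussian noises.

\begin{problem}
Does Theorem \ref{Theorem: Main} hold on $\mbb R^d/\mbb Z^d$, up to the full isometry group of that torus?
\end{problem}

\begin{problem}
We have not optimized the decay exponent $s$ in Assumption \ref{Assumption: Noise}. For which $s$ is the spectrum maximally rigid? Does the spectrum determine the potential when the noise is analytic?
\end{problem}

\subsection{Organization}

Section \ref{Section: Main Result} contains the definitions and the main results. Section \ref{Section: Outline} reduces the results to a sequence of lemmas, and Section \ref{Section: Technical} proves these lemmas.

\section{Setup and Main Result}
\label{Section: Main Result}

\subsection{Schr\"odinger Operators on Flat Tori}
\label{Section: Setup}

Let $d\geq2$, let $\Ga\subset\mbb R^d$ be a lattice of full rank, and let $\mbb T=\mbb R^d/\Ga$. The following assumption is in force throughout. It holds for all lattices outside a countable union of hypersurfaces.

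\begin{assumption}
\label{Assumption: Lattice}
If $\ell,\ell'\in\Ga$ and $|\ell|=|\ell'|$, then $\ell'=\pm\ell$.
\end{assumption}

Let $\La:=\{m\in\mbb R^d:m\cdot\ell\in2\pi\mbb Z\text{ for all }\ell\in\Ga\}$. After a dilation, which does not affect any of our statements, we may assume that $|m|\geq1$ for all $m\in\La\setminus\{0\}$. Potentials are always real-valued, and we write
\[q(x)=\sum_{m\in\La}q_m\ee^{\ii m\cdot x},\qquad\|q\|_{W^k}^2:=\sum_{m\in\La}(1+|m|)^{2k}|q_m|^2.\]
We denote the corresponding Sobolev space by $W^k$. The letter $k$ always stands for an integer larger than $d/2$, so that $\sum_m|q_m|<\infty$ for $q\in W^k$. A prime, as in $q'$, never denotes a derivative.

For $q\in W^k$, the operator $H_q:=-\Delta+q$ on $L^2(\mbb T)$ has eigenvalues $\la_1(q)\leq\la_2(q)\leq\cdots$ tending to infinity, each of which is continuous in $q$. We set $\Pi_q:=\sum_n\de_{\la_n(q)}$.

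\begin{assumption}
\label{Assumption: Noise}
Let $s>2d+13$. The noise is
\[\xi(x)=\sum_{m\in\La}\si_m\zeta_m\ee^{\ii m\cdot x},\]
where $\zeta_0$ is a standard real Gaussian, the other $\zeta_m$ are standard complex Gaussians, and these variables are independent except that $\zeta_{-m}=\overline{\zeta_m}$. The numbers $\si_m=\si_{-m}\geq0$ and the potential $V$ are deterministic, and for some $c,C>0$,
\[c|m|^{-s}\leq\si_m\leq C|m|^{-s},\qquad|V_m|\leq C|m|^{-s},\qquad m\neq0.\]
\end{assumption}

For example, $V$ can be any smooth function, and $\xi$ can be the Mat\'ern field obtained by applying $(1-\Delta)^{-s/2}$ to a white noise of any positive variance.

\subsection{Main Result}

\begin{definition}
We write $q\sim q'$ if $\Pi_q-\Pi_{q'}$ has finite support. That is, the two spectra agree, with multiplicities, once finitely many eigenvalues are removed from each; the numbers removed need not be equal. We say that $q$ is \emph{spectrally determined} in a class $\mc C$ of potentials if every $q'\in\mc C$ with $q'\sim q$ has the form $q'(x)=q(x_0+x)$ or $q'(x)=q(x_0-x)$ for some $x_0\in\mbb T$.
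\end{definition}

\begin{theorem}
\label{Theorem: Main}
Let $q=V+\xi$ satisfy Assumption \ref{Assumption: Noise}, and let $k$ be the largest integer less than $s-d/2$, so that $q\in W^k$ almost surely.
\begin{enumerate}
\item Almost surely, $q$ is spectrally determined in $W^k$.
\item For every Borel set $B\subset\mbb R$ that is bounded above, there is a deterministic measurable map $F_B$ such that
\[\Pi_q|_B=F_B\big(\Pi_q|_{B^c}\big)\qquad\text{almost surely.}\]
\end{enumerate}
\end{theorem}

In part (1), the competitor $q'$ is an arbitrary element of $W^k$. It is not assumed to be close to $q$, or to be typical for the noise.

\begin{theorem}
\label{Theorem: Residual}
The set of potentials that are spectrally determined in $C^\infty(\mbb T)$ contains a dense $G_\de$ subset of $C^\infty(\mbb T)$.
\end{theorem}

The first step of the proof also shows that number rigidity alone requires nothing of the noise except regularity.

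\begin{proposition}
\label{Proposition: Number}
Let $k>d/2$, and let $q$ be any random element of $W^k$. For every Borel set $B$ that is bounded above, $\Pi_q(B)$ is almost surely equal to a measurable function of $\Pi_q|_{B^c}$.
\end{proposition}

\section{Proof Outline}
\label{Section: Outline}

We now state the lemmas on which the proofs rest and deduce the main results from them.

\begin{notation}
A subspace $P\subset\mbb R^d$ is \emph{rational} if it is spanned by vectors of $\La$, and we then write $q^P(x):=\sum_{m\in\La\cap P}q_m\ee^{\ii m\cdot x}$. If $P$ is a plane, then $m\wedge w$ denotes the determinant of $m,w\in P$ in a fixed orthonormal basis of $P$. For $w\in\La\setminus\{0\}$, we let $h(w)$ be the largest integer $h$ such that $w\in h\La$. We call $w$ \emph{primitive} if $h(w)=1$. The values of the constants $c,C>0$ may change from line to line.
\end{notation}

\subsection{Step 1 - The Semigroup at Complex Times}

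Let $g(u):=|u|(1-|u|)$. For $\mbf m\in\La^p$ with $m_1+\cdots+m_p=0$ and $\mbf u\in[0,1]^p$, define
\[Q(\mbf m,\mbf u):=-\sum_{i<j}(m_i\cdot m_j)\,g(u_i-u_j),\qquad\chi_\ell(\mbf m,\mbf u):=\exp\Big(\ii\sum_iu_i\,m_i\cdot\ell\Big).\]
For $q\in W^k$, $\ell\in\Ga$ and $0\leq j\leq k+2$, we set
\begin{align}
\label{Equation: Coefficients}
a_j(\ell;q):=\sum_{p=0}^j\frac1{p!\,(j-p)!}\sum_{m_1+\cdots+m_p=0}q_{m_1}\cdots q_{m_p}\int_{[0,1]^p}\chi_\ell\,Q^{j-p}\dd\mbf u,
\end{align}
with $0^0=1$. We will see that these sums converge absolutely. Note that $a_1(\ell;q)=q_0$.

The numbers $a_j(\ell;q)$ describe the contribution to $\Tr[\ee^{-tH_q}]$ of the loops that wind around the torus along $\ell$. This contribution carries the factor $\ee^{-|\ell|^2/4t}$. For $\ell\neq0$, it is therefore negligible as $t\to0$ on the real axis. We instead let $t\to0$ along a circle tangent to the imaginary axis, on which this factor has constant modulus.

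\begin{lemma}
\label{Lemma: Trace}
Let $q,q'\in W^k$ with $q\sim q'$.
\begin{enumerate}
\item For every rational subspace $P$, every $j\leq k+2$ and every $\ell\in\Ga$, one has $a_j(\ell;q^P)=a_j(\ell;(q')^P)$, except possibly when $P=\mbb R^d$ and $\ell=0$. In particular, $q_0=q'_0$.
\item The signed measure $\Pi_q-\Pi_{q'}$ has total mass zero.
\end{enumerate}
\end{lemma}

\subsection{Step 2 - Quadratic and Cubic Invariants}
\label{Section: Step 2}

For a primitive vector $\ga$, an integer $0\leq r\leq k$, and a rational plane $P$ containing $\ga$, define
\begin{align}
\nonumber
\|q\|_{\ga,r}^2&:=\sum_{n\geq1}n^{2r}|q_{n\ga}|^2,\\
\label{Equation: Cubic}
X_P(\ga;q)&:=\sum_{n\geq1}\ \sum_{\substack{m,w\in(\La\cap P)\setminus\mbb R\ga\\m+w=n\ga}}\frac{m\cdot w}{(m\wedge\ga)^2}\,\Re\big(\overline{q_{n\ga}}\,q_mq_w\big).
\end{align}

\begin{lemma}
\label{Lemma: Invariants}
Let $q,q'\in W^k$ with $q\sim q'$ and $\|q\|_{W^1}\leq M$. For all $\ga$, $r$ and $P$ as above,
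\begin{gather}
\label{Equation: Line Norms}
\|q'\|_{\ga,0}=\|q\|_{\ga,0},\qquad\big|\|q'\|_{\ga,r}^2-\|q\|_{\ga,r}^2\big|\leq C|\ga|^{-2}\|q\|_{\ga,r}^2,\\
\label{Equation: Cubic Invariance}
X_P(\ga;q')=X_P(\ga;q),
\end{gather}
where $C$ depends only on $\Ga$, $k$ and $M$.
\end{lemma}

Thus the Fourier coefficients of every competitor are controlled by $q$ alone. Indeed, if we define the envelope
\[A_q(w):=h(w)^{-k}\,\|q\|_{w/h(w),k},\qquad w\in\La\setminus\{0\},\]
then \eqref{Equation: Line Norms} and the inequality $\|q\|_{\ga,r}\leq|\ga|^{-r}\|q\|_{W^r}$ give
\begin{align}
\label{Equation: Envelope}
|q'_w|\leq CA_q(w),\qquad|q'_w|\leq C|w|^{-r}\|q\|_{W^r}\quad(r\leq k).
\end{align}

\subsection{Step 3 - Probes}
\label{Section: Step 3}

Suppose that $q$ has unusually large coefficients at three neighboring high frequencies $\ga_0,\ga_1,\ga_2$. By \eqref{Equation: Line Norms}, so does $q'$. For both potentials, the sum $X_P(\ga_i;\cdot)$ is then dominated by a few terms, which involve these coefficients and those at the low frequencies $\ga_i-\ga_j$. To make this precise, we need high frequencies for which the denominators in \eqref{Equation: Cubic} and the envelope are under control.

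A \emph{triangle} is a triple $v=(v_0,v_1,v_2)$ of non-collinear points of $\La$. Only the differences $v_i-v_j$ will matter, so we normalize $v_0=0$ unless stated otherwise. We let $P$ be the plane spanned by $v_1$ and $v_2$, and for $\ga\in\La\cap P$ we write $\ga_i:=\ga+v_i$.

\begin{lemma}
\label{Lemma: Frequencies}
For every triangle $v$, there are an infinite set $\mc G\subset\La\cap P$, a unit vector $e\in P$ and a constant $C$ with the following properties.
\begin{enumerate}
\item One has $\ga/|\ga|\to e$ as $|\ga|\to\infty$ in $\mc G$, and $e$ is neither parallel nor orthogonal to any side of $v$.
\item For all $\ga\in\mc G$ and $i\in\{0,1,2\}$, the vector $\ga_i$ is primitive and $|\ga|\geq10|v_i|$.
\item For all $\ga\in\mc G$, $i\in\{0,1,2\}$, $n\geq1$ and $m\in(\La\cap P)\setminus\mbb R\ga_i$,
\begin{align}
\label{Equation: Arithmetic}
|m\wedge\ga_i|\geq\frac{|\ga|}{C|m|^2},\qquad h(n\ga_i-m)\leq Cn^4|m|^3.
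\end{align}
\end{enumerate}
\end{lemma}

We fix one such pair $(\mc G,e)$ for every triangle. For $z=(z_0,z_1,z_2)\in\mbb C^3$, we define $L(q,z)\in\mbb R^3$ by
\[L_i(q,z):=\sum_{j\neq i}\ka_{ij}\Re\big(\overline{z_i}\,q_{v_i-v_j}z_j\big),\qquad\ka_{ij}:=\frac{(v_i-v_j)\cdot e}{\big((v_i-v_j)\wedge e\big)^2}.\]
Note that $\ka_{ij}=-\ka_{ji}\neq0$.

\begin{definition}[Probe]
\label{Definition: Probe}
Fix a triangle and integers $8\leq r\leq k$. For $\ga\in\mc G$, let $S_\ga(q)$ be the supremum of the numbers
\begin{align}
\label{Equation: Background}
\Big(\sum_{n\geq2}n^{2k}|q_{n\ga_i}|^2\Big)^{1/2}\qquad\text{and}\qquad\frac{|w|}{|\ga|}\cdot\frac{A_q(w)}{(n|m|)^{r-8}}.
\end{align}
Here $i\in\{0,1,2\}$, and the second expression ranges over all $n\geq1$ and $m,w\in\La\cap P$ such that
\[m+w=n\ga_i,\qquad|m|\leq|w|,\qquad w\notin\mbb R\ga_0\cup\mbb R\ga_1\cup\mbb R\ga_2.\]
Given $z\in\mbb C^3$ and $\de\in(0,1)$, we say that $q$ has a \emph{$(z,\de)$-probe} if there are $\ga\in\mc G$ with $|\ga|>1/\de$ and $\eps>0$ such that
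\[S_\ga(q)<\de\eps\qquad\text{and}\qquad|q_{\ga_i}-\eps z_i|<\de\eps\quad(i=0,1,2).\]
\end{definition}

The quantity $S_\ga$ is a seminorm that does not depend on the coefficients $q_{\pm\ga_i}$. In \eqref{Equation: Background}, one has $|w|\geq n|\ga_i|/2$ and $A_q(w)\leq|w|^{-k}\|q\|_{W^k}$. Hence
\begin{align}
\label{Equation: Seminorm}
S_\ga(q)\leq C|\ga|^{-k}\|q\|_{W^k}.
\end{align}

\begin{lemma}
\label{Lemma: Probe}
Fix a triangle, integers $8\leq r\leq k$, a vector $z\in\mbb C^3$, and $M,\eta>0$. There is $\de>0$ with the following property. If $q\in W^k$ has a $(z,\de)$-probe and $\|q\|_{W^r}\leq M$, then every $q'\in W^k$ with $q'\sim q$ satisfies
\begin{align}
\label{Equation: Range}
\min\big\{|L(q',z')-L(q,z)|:z'\in\mbb C^3,\ |z'_i|=|z_i|\text{ for }i=0,1,2\big\}\leq\eta.
\end{align}
\end{lemma}

Typical potentials have probes of every shape:

\begin{lemma}
\label{Lemma: Existence}
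Fix a triangle and $z\in\mbb C^3$.
\begin{enumerate}
\item Let $q$ and $k$ be as in Theorem \ref{Theorem: Main}, and take $r=k$. For every $\de\in(0,1)$, almost surely, $q$ has a $(z,\de)$-probe.
\item For every $\eta>0$, there is an open dense set $\mc U\subset C^\infty(\mbb T)$ such that \eqref{Equation: Range} holds for every $q\in\mc U$ and every smooth $q'\sim q$.
\end{enumerate}
\end{lemma}

\subsection{Step 4 - Inversion and Conclusion}

We have no control over the phases of $z'$ in \eqref{Equation: Range}. So \eqref{Equation: Range} only says that the values of $L(q,\cdot)$ on a product of circles are also values of $L(q',\cdot)$ there. This inclusion turns out to be enough.

We say that $q$ has \emph{independent phases} if $q_m\neq0$ for all $m\neq0$, and if the numbers $q_m/|q_m|$, with one $m$ taken from each pair $\pm m$, satisfy no nontrivial multiplicative relation with integer exponents.

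\begin{lemma}
\label{Lemma: Inversion}
Let $q,q'\in W^k$ with $q\sim q'$, and suppose that $q$ has independent phases. If \eqref{Equation: Range} holds for every triangle, every $z\in(\mbb Q+\ii\mbb Q)^3$ and every rational $\eta>0$, then $q'(x)=q(x_0\pm x)$ for some $x_0\in\mbb T$ and some choice of sign.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{Theorem: Main} and \ref{Theorem: Residual} and Proposition \ref{Proposition: Number}]
The potentials without independent phases form a countable union of sets, each defined by one nontrivial equation in finitely many Fourier coefficients. Each of these sets is null under Assumption \ref{Assumption: Noise} and nowhere dense in $C^\infty(\mbb T)$. Theorem \ref{Theorem: Residual} now follows from Lemma \ref{Lemma: Existence}(2), Lemma \ref{Lemma: Inversion} and Baire's theorem.

In the setting of Theorem \ref{Theorem: Main}, let $\Omega\subset W^k$ be the Borel set of potentials that have independent phases, and that have a $(z,\de)$-probe with $r=k$ for every triangle and all rational $z$ and $\de$. This set has probability one by Lemma \ref{Lemma: Existence}(1). Its elements are spectrally determined in $W^k$ by Lemmas \ref{Lemma: Probe} and \ref{Lemma: Inversion}. This proves Theorem \ref{Theorem: Main}(1).

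Next, consider the Borel maps $f(q):=\Pi_q|_{B^c}$ and $G(q):=\Pi_q|_B$ on $\Omega$. If $f(q)=f(q')$, then $q\sim q'$ because $B$ is bounded above, and hence $G(q)=G(q')$. For every Borel set $D$, the analytic sets $f(G^{-1}(D))$ and $f(G^{-1}(D^c))$ are therefore disjoint. By Lusin's separation theorem \cite[Theorem 14.7]{Ke}, some Borel set contains the first and avoids the second. Thus $G$ is $\si(f)$-measurable, so that $G=F_B\circ f$ for a measurable map $F_B$. This proves Theorem \ref{Theorem: Main}(2).

By Lemma \ref{Lemma: Trace}(2), the same argument applies with $\Omega=W^k$ and $G(q)=\Pi_q(B)$, for any $k>d/2$. This proves Proposition \ref{Proposition: Number}.
\end{proof}

\section{Technical Results}
\label{Section: Technical}

\subsection{Proof of Lemma \ref{Lemma: Trace}}

\subsubsection{A trace formula}

For $m_1+\cdots+m_p=0$ and $\mbf u\in[0,1]^p$, let
\[Y(\tau):=\sum_im_i\mbf 1_{\{u_i\leq\tau\}},\qquad\bar Y:=\int_0^1Y(\tau)\dd\tau=-\sum_iu_im_i.\]
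If $\tau$ is uniform on $[0,1]$, then $\mbf 1_{\{u_i\leq\tau\}}-\mbf 1_{\{u_j\leq\tau\}}$ has variance $g(u_i-u_j)$. Polarization and $\sum_im_i=0$ therefore give
\[Q=\int_0^1|Y(\tau)-\bar Y|^2\dd\tau\geq0.\]
We have $Q=0$ when $p\leq1$. For $p\geq2$, let $\mu_1\geq\mu_2$ be the two largest of the $|m_i|$. Then $\mu_1\leq p\mu_2$, and so $Q\leq p^2\mu_1^2\leq p^3\mu_1\mu_2$. Applying the Cauchy--Schwarz inequality to these two frequencies, with the others held fixed, we obtain
\begin{align}
\label{Equation: Multilinear}
\sum_{m_1+\cdots+m_p=0}|q_{m_1}\cdots q_{m_p}|\,\sup_{\mbf u}Q^r\leq C_{p,r}\Big(\sum_m|q_m|\Big)^{p-2}\sum_m|m|^{2r}|q_m|^2
\end{align}
for $0\leq r\leq k$. In particular, \eqref{Equation: Coefficients} converges absolutely and is bounded uniformly in $\ell$. The substitution $u_i\mapsto1-u_i$ shows that $a_j(-\ell;q)=a_j(\ell;q)$.

Let $\Re t>0$. We expand $\ee^{-tH_q}$ in a Dyson series with respect to the bounded perturbation $q$, and take the trace in the Fourier basis. This gives
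\[\Tr[\ee^{-tH_q}]=\sum_{p\geq0}\frac{(-t)^p}{p!}\sum_{m_1+\cdots+m_p=0}q_{m_1}\cdots q_{m_p}\int_{[0,1]^p}\sum_{w\in\La}\ee^{-t\int_0^1|w+Y(\tau)|^2\dd\tau}\dd\mbf u.\]
The integral in the exponent equals $|w+\bar Y|^2+Q$, so all the sums converge absolutely. Poisson summation in $w$ yields
\begin{align}
\label{Equation: Trace Formula}
\Tr[\ee^{-tH_q}]=\frac{|\mbb T|}{(4\pi t)^{d/2}}\sum_{\ell\in\Ga}\ee^{-|\ell|^2/4t}Z_\ell(t),
\end{align}
where
\[Z_\ell(t):=\sum_{p\geq0}\frac{(-t)^p}{p!}\sum_{m_1+\cdots+m_p=0}q_{m_1}\cdots q_{m_p}\int_{[0,1]^p}\chi_\ell\,\ee^{-tQ}\dd\mbf u.\]

Put $J:=k+2$. Since $|\ee^{-tQ}|\leq1$, the terms with $p>J$ contribute $O(|t|^{J+1})$. For $2\leq p\leq J$, we replace $\ee^{-tQ}$ by its Taylor polynomial of degree $J-p\leq k$. The error is at most $C|tQ|^{J-p}\min\{1,|t|Q\}$. By \eqref{Equation: Multilinear} and dominated convergence,
\begin{align}
\label{Equation: Expansion}
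Z_\ell(t)=\sum_{j=0}^J(-t)^ja_j(\ell;q)+o(|t|^J)
\end{align}
as $t\to0$ in the right half-plane, uniformly in $\ell$.

\subsubsection{Separating the loops}

Since $q\sim q'$, the function
\[f(t):=\Tr[\ee^{-tH_q}]-\Tr[\ee^{-tH_{q'}}]\]
is a finite sum of exponentials. Hence $|\mbb T|^{-1}(4\pi t)^{d/2}f(t)=\sum_\nu b_\nu t^\nu$ is a convergent series over $\nu\in\{0,\frac12,1,\ldots\}$, and $b_{d/2}=|\mbb T|^{-1}(4\pi)^{d/2}f(0)$.

Take $t=\frac1{4(1+\ii y)}$ with $y\to+\infty$, and define
\[D_\nu(y):=(-1)^\nu\sum_{\ell\in\Ga}\big(a_\nu(\ell;q)-a_\nu(\ell;q')\big)\ee^{-|\ell|^2}\ee^{-\ii y|\ell|^2}\]
for integers $\nu\leq J$. For the other values of $\nu\leq J$, put $D_\nu:=0$. By \eqref{Equation: Trace Formula} and \eqref{Equation: Expansion},
\[\sum_{\nu\leq J}t^\nu\big(D_\nu(y)-b_\nu\big)=o(|t|^J).\]
Each $D_\nu-b_\nu$ is an absolutely convergent trigonometric series in $y$. Its coefficient at the frequency $\omega$ is the limit of the averages of $\ee^{\ii\omega y}(D_\nu(y)-b_\nu)$ over $[0,R]$ as $R\to\infty$. Suppose that one of these series has a nonzero coefficient, and take the smallest such $\nu$. Dividing by $t^\nu$ shows that $D_\nu(y)-b_\nu\to0$, so that all of its coefficients vanish, a contradiction.

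Thus every coefficient is zero. By Assumption \ref{Assumption: Lattice}, the frequency $|\ell|^2$ comes only from $\pm\ell$. Since $a_j$ is even in $\ell$, we conclude that
\begin{align}
\label{Equation: Full Space}
a_j(\ell;q)=a_j(\ell;q'),\qquad\ell\neq0,\quad j\leq k+2.
\end{align}
From the frequency zero, we find that $b_{d/2}=0$ if $d$ is odd, and that
\begin{align}
\label{Equation: Even}
b_{d/2}=\pm\big(a_{d/2}(0;q)-a_{d/2}(0;q')\big)\qquad\text{if $d$ is even.}
\end{align}

\subsubsection{Passing to subspaces}

Let $P\neq\mbb R^d$ be rational. Then $\Ga\cap P^\perp$ is a lattice of full rank in $P^\perp$. Choose $\omega\in P^\perp$ that is not orthogonal to any $m\in\La\setminus P$, and let $\ell_N$ be a point of $\Ga\cap P^\perp$ closest to $N\omega$. For every $\ell\in\Ga$, the number $m\cdot(\ell+\ell_N)$ equals $m\cdot\ell$ if $m\in P$, and tends to infinity in absolute value if $m\in\La\setminus P$. By the Riemann--Lebesgue lemma and dominated convergence,
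\[\lim_{N\to\infty}a_j(\ell+\ell_N;q)=a_j(\ell;q^P).\]
Together with \eqref{Equation: Full Space}, this proves part (1).

Part (2) says that $f(0)=0$, so it remains to show that \eqref{Equation: Even} vanishes. For a rational subspace $P$, let $c(P;q)$ be the contribution to $a_{d/2}(0;q)$ of the tuples $\mbf m$ that span exactly $P$. Then $a_{d/2}(0;q^P)=\sum_{P'\subset P}c(P';q)$. By part (1) and induction on the dimension, $c(P;q)=c(P;q')$ for all $P\neq\mbb R^d$. A tuple of length at most $d/2$ cannot span $\mbb R^d$, and hence $a_{d/2}(0;q)=a_{d/2}(0;q')$.\qed

\subsection{Proof of Lemma \ref{Lemma: Invariants}}

Since $q_0=q_0'$, we may subtract this constant from both potentials and assume that $q_0=q_0'=0$.

Consider $a_{r+2}(0;q^{\mbb R\ga})$. The term with $p=2$ equals $c_r|\ga|^{2r}\|q\|_{\ga,r}^2$, where $c_r=\frac1{r!}\int_0^1g(u)^r\dd u>0$. We bound the terms with $p\geq3$ using \eqref{Equation: Multilinear} and $\sum_n|q_{n\ga}|\leq C\|q\|_{\ga,1}$. This gives
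\[a_{r+2}(0;q^{\mbb R\ga})=c_r|\ga|^{2r}\big(\|q\|_{\ga,r}^2+R_r(q)\big),\]
where $R_0=0$ and
\[|R_r(q)|\leq C|\ga|^{-2}\,\|q\|_{\ga,r-1}^2\sum_{p=3}^{r+2}\|q\|_{\ga,1}^{p-2},\qquad r\geq1.\]
By Lemma \ref{Lemma: Trace}, we have
\begin{align}
\label{Equation: Remainders}
\|q'\|_{\ga,r}^2-\|q\|_{\ga,r}^2=R_r(q)-R_r(q').
\end{align}
The case $r=0$ is the first claim in \eqref{Equation: Line Norms}. For $r=1$, put $x=\|q'\|_{\ga,1}$ and $y=\|q\|_{\ga,1}\leq M$. Then $x^2\leq y^2+CM(x+y)y$, and hence $x\leq Cy\leq CM$. Now suppose that $\|q'\|_{\ga,r-1}\leq C\|q\|_{\ga,r-1}$ for some $1\leq r\leq k$. Then both remainders in \eqref{Equation: Remainders} are at most $C|\ga|^{-2}\|q\|_{\ga,r}^2$ in absolute value. This proves \eqref{Equation: Line Norms} for $r$, and it also gives the induction hypothesis for $r+1$.

We turn to \eqref{Equation: Cubic Invariance}. Since $\Ga\cap\ga^\perp$ spans $\ga^\perp$, we can choose $\ell\in\Ga$ that is orthogonal to $\ga$ but not to $P$. There is then $\rho\neq0$ such that $m\cdot\ell=\rho\,(m\wedge\ga)$ for all $m\in P$. We examine how $a_4(N\ell;q^P)$ depends on the integer $N\geq1$; note that $k+2\geq4$. The function $g$ on $[-1,1]$ extends to a $1$-periodic function, and for $\alpha\in2\pi\mbb Z\setminus\{0\}$,
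\[\int_0^1\ee^{\ii\alpha u}\dd u=0,\qquad\int_0^1\ee^{\ii\alpha u}g(u)\dd u=-\frac2{\alpha^2},\qquad\int_0^1\ee^{\ii\alpha u}g(u)^2\dd u=-\frac{24}{\alpha^4}.\]
So the term with $p=4$ does not depend on $N$, and the term with $p=2$ is a constant plus a multiple of $N^{-4}$. By symmetry, the term with $p=3$ equals
\[-\frac12\sum_{\substack{m_1,m_2,m_3\in\La\cap P\\m_1+m_2+m_3=0}}q_{m_1}q_{m_2}q_{m_3}\,(m_2\cdot m_3)\int_{[0,1]^3}\chi_{N\ell}\,g(u_2-u_3)\dd\mbf u.\]
The integral over $u_1$ vanishes unless $m_1=-n\ga$ for some $n\in\mbb Z$. In that case, the remaining integral is $1/6$ if $m_2\in\mbb R\ga$, and $-2(N\rho)^{-2}(m_2\wedge\ga)^{-2}$ otherwise. The terms with $n=0$ vanish because $q_0=0$, and the contributions of $n$ and $-n$ are complex conjugates. Therefore $a_4(N\ell;q^P)$ is a polynomial in $N^{-2}$ whose linear coefficient is $2\rho^{-2}X_P(\ga;q)$. By Lemma \ref{Lemma: Trace}, this polynomial is the same for $q$ and $q'$.\qed

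\subsection{Proof of Lemma \ref{Lemma: Frequencies}}

We identify $\La\cap P$ with $\mbb Z^2$. This changes lengths and determinants by bounded factors, and it does not change $h$. Let $D$ be a closed square, with sides parallel to the coordinate axes, that avoids the lines through the origin that are parallel or orthogonal (in the original metric) to a side of $v$. For large $N$, let $\ga$ be uniform on $\mbb Z^2\cap ND$, so that $|\ga|$ is comparable to $N$. We show that properties (2) and (3) hold with positive probability, for a constant that does not depend on $N$. We then obtain $\mc G$ by choosing one such $\ga$ for each large $N$ and passing to a subsequence along which $\ga/|\ga|$ converges.

Let $h,n\geq1$ and $m\in\mbb Z^2$. The condition $n\ga_i-m\in h\mbb Z^2$ confines each coordinate of $\ga$ to at most one residue class modulo $h/\gcd(h,n)$. Hence, for every fixed $K$,
\begin{align}
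\label{Equation: Divisibility}
\mbf P[n\ga_i-m\in h\mbb Z^2]\leq C\Big(\frac nh+\frac1N\Big)^2\leq C_K\frac{n^2}{h^2}\qquad\text{if }h\leq KnN.
\end{align}

We first treat primitivity. For each prime $p$, at most three of the $p^2$ residue classes of $\ga$ make some $\ga_i$ divisible by $p$. By the Chinese remainder theorem, the probability that no prime $p\leq p_0$ divides any $\ga_i$ converges, as $N\to\infty$, to a limit that is at least $c_*:=\prod_p(1-3p^{-2})>0$. Any prime that divides $\ga_i$ is at most $CN$. So, by \eqref{Equation: Divisibility}, the primes $p>p_0$ contribute a probability of at most $C/p_0$. Taking $p_0$ large, we see that for large $N$ all three $\ga_i$ are primitive with probability at least $c_*/2$.

Next, fix $n\geq1$ and $m\neq0$. Suppose that $w=n\ga_i-m$ is nonzero and that $h(w)>C_0n^4|m|^3$. Since $h(w)\leq C(nN+|m|)$, this forces $h(w)\leq2CnN$ once $C_0\geq2C$. Summing \eqref{Equation: Divisibility} over $h$, we find that this event has probability at most $CC_0^{-1}n^{-2}|m|^{-3}$.

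Finally, fix $m\neq0$ and consider the event $0<|m\wedge\ga_i|\leq N/(C_0|m|^2)$. It is empty unless $|m|\leq N$. The integer $m\wedge\ga_i$ is a multiple of $h(m)$, so it takes at most $2N/(C_0|m|^2h(m))$ values on this event. Each value is attained by at most $CNh(m)/|m|$ points $\ga$. The event therefore has probability at most $CC_0^{-1}|m|^{-3}$.

Summing the last two bounds over their indices gives at most $C/C_0$. This is less than $c_*/2$ when $C_0$ is large.\qed

\subsection{Proof of Lemma \ref{Lemma: Probe}}

Let $\ga$ and $\eps$ be as in Definition \ref{Definition: Probe}. In this proof, constants depend on $\Ga$, the triangle, $r$, $k$, $z$ and $M$. They do not depend on $q$, $q'$, $\ga$, $\eps$ or $\de$.

We first describe $q'$ on the three lines $\mbb R\ga_i$. The definition of a probe gives
\[\|q\|_{\ga_i,0}=\eps\big(|z_i|+O(\de)\big),\qquad0\leq\|q\|_{\ga_i,k}^2-\|q\|_{\ga_i,0}^2\leq\de^2\eps^2.\]
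By \eqref{Equation: Line Norms} and $|\ga|>1/\de$, it follows that
\[\sum_{n\geq2}(n^{2k}-1)|q'_{n\ga_i}|^2=\|q'\|_{\ga_i,k}^2-\|q'\|_{\ga_i,0}^2\leq C\de^2\eps^2.\]
Using $\|q'\|_{\ga_i,0}=\|q\|_{\ga_i,0}$ once more, we find $z'\in\mbb C^3$ with $|z_i'|=|z_i|$ such that
\begin{align}
\label{Equation: Competitor Probe}
q'_{\ga_i}=\eps\big(z_i'+O(\de)\big),\qquad|q'_{n\ga_i}|\leq C\de\eps|n|^{-k}\quad(|n|\geq2).
\end{align}

We now estimate $|\ga|X_P(\ga_i;q')$. The summand in \eqref{Equation: Cubic} is symmetric in $m$ and $w$, so it suffices to consider the terms with $|m|\leq|w|$. By \eqref{Equation: Arithmetic} and the second bound in \eqref{Equation: Envelope}, such a term contributes at most
\begin{align}
\label{Equation: One Term}
C|m|^{5-r}\cdot|q'_{n\ga_i}|\cdot\frac{|w|}{|\ga|}|q'_w|
\end{align}
in absolute value. There are three cases.
\begin{enumerate}
\item The vector $w$ lies on none of the lines $\mbb R\ga_j$. By the first bound in \eqref{Equation: Envelope} and $S_\ga(q)<\de\eps$, the last factor of \eqref{Equation: One Term} is at most $C\de\eps(n|m|)^{r-8}$. Since $|q'_{n\ga_i}|\leq C\eps n^{-k}$, the term is at most $C\de\eps^2n^{-8}|m|^{-3}$.
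\item We have $w=l\ga_j$, where $n\geq2$ or $|l|\geq2$. By \eqref{Equation: Competitor Probe} and $r\geq8$, the term is again at most $C\de\eps^2n^{-8}|m|^{-3}$.
\item We have $n=1$ and $w=\pm\ga_j$, where necessarily $j\neq i$. The sign $-$ would give $|m|=|\ga_i+\ga_j|>|w|$, so it does not occur. The sign $+$ gives $m=v_i-v_j$, and in this case $|m|<|w|$.
\end{enumerate}
Since $m$ ranges over a two-dimensional lattice, the first two cases contribute $O(\de\eps^2)$ in total. In the third case,
\[|\ga|\,\frac{(v_i-v_j)\cdot\ga_j}{\big((v_i-v_j)\wedge\ga_i\big)^2}\longrightarrow\ka_{ij}\qquad\text{as }|\ga|\to\infty\text{ in }\mc G,\]
and $|q'_{v_i-v_j}|\leq C$ by \eqref{Equation: Envelope}. Restoring the terms with $|m|>|w|$, we obtain
\[\frac{|\ga|}{2\eps^2}X_P(\ga_i;q')=L_i(q',z')+o(1)\qquad\text{as }\de\to0,\]
uniformly in $q$, $q'$, $\ga$ and $\eps$. The same computation applies to $q$ itself, with $z'=z$. By \eqref{Equation: Cubic Invariance}, the two left-hand sides are equal. Hence $|L(q',z')-L(q,z)|\leq\eta$ when $\de$ is small enough.\qed

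\subsection{Proof of Lemma \ref{Lemma: Existence}}

\subsubsection{Gaussian potentials}

Put $a:=s-k$, so that $d/2<a\leq d/2+1$. The assumption $s>2d+13$ implies that
\begin{align}
\label{Equation: Exponents}
s>4a+9,\qquad\text{or equivalently}\qquad k>3a+9.
\end{align}
We have $\mbf E[|q_m|^2]\leq C|m|^{-2s}$ and $\sum_nn^{-2a}<\infty$. Therefore $\mbf E[\|q\|_{w,k}^2]\leq C|w|^{-2s}$ for primitive $w$, and
\[\mbf E[A_q(w)^2]\leq C\,h(w)^{2a}|w|^{-2s},\qquad w\in\La\setminus\{0\}.\]
We bound $S_\ga(q)^2$ by the sum of the squares of all the numbers in \eqref{Equation: Background}. Using $|w|\geq cn|\ga|$ and the second inequality in \eqref{Equation: Arithmetic}, we get
\[\mbf E[S_\ga(q)^2]\leq C|\ga|^{-2s}\Big(1+\sum_{n\geq1}n^{2-2s+8a}\sum_{m\in(\La\cap P)\setminus\{0\}}|m|^{6a-2(k-8)}\Big).\]
Both sums converge by \eqref{Equation: Exponents}. Thus $\mbf E[S_\ga(q)^2]\leq C|\ga|^{-2s}$, uniformly in $\ga\in\mc G$.

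Let $F$ be the event that $q$ has no $(z,\de)$-probe. It is measurable, since having a probe is an open condition on $W^k$ by \eqref{Equation: Seminorm}. Fix $T>0$, put $\eps_\ga:=T|\ga|^{-s}$, and define
\[E_\ga:=\big\{|q_{\ga_i}-\eps_\ga z_i|<\de\eps_\ga\text{ for }i=0,1,2\big\}.\]
The three variables $|\ga|^sq_{\ga_i}$ are independent complex Gaussians. Their means are bounded, and their variances are bounded above and below. Hence $\inf_{\ga\in\mc G}\mbf P[E_\ga]>0$.

On $F\cap E_\ga$ we must have $S_\ga(q)\geq\de\eps_\ga$. Since $S_\ga(q)$ is independent of $E_\ga$, Chebyshev's inequality gives
\[\mbf P[F\cap E_\ga]\leq\frac C{\de^2T^2}\,\mbf P[E_\ga],\qquad|\ga|>1/\de,\]
where $C$ does not depend on $T$. On the other hand, $F$ can be approximated in probability by events that depend on finitely many $\zeta_m$, and each such event is independent of $E_\ga$ for large $|\ga|$. So $\mbf P[F\cap E_\ga]-\mbf P[F]\mbf P[E_\ga]\to0$ as $|\ga|\to\infty$. It follows that $\mbf P[F]\leq C(\de T)^{-2}$. Letting $T\to\infty$ proves part (1).

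\subsubsection{Generic smooth potentials}

Take $r=8$. For integers $k>\max\{10,d/2\}$ and $M\geq1$, let $\de_{k,M}$ be the number provided by Lemma \ref{Lemma: Probe}. Let $\mc U$ be the set of smooth $q$ such that, for some $k$ and $M$, one has $\|q\|_{W^8}<M$ and $q$ has a $(z,\de_{k,M})$-probe with respect to the exponent $k$. This set is open by \eqref{Equation: Seminorm}, and it has the required property by Lemma \ref{Lemma: Probe}.

To see that $\mc U$ is dense, fix a smooth $q$, an integer $M>\|q\|_{W^8}$, and any $k$ as above. For $\ga\in\mc G$, put $\eps:=|\ga|^{1-k}$ and
\[q^{(\ga)}(x):=q(x)+2\eps\sum_{i=0}^2\Re\big(z_i\ee^{\ii\ga_i\cdot x}\big).\]
As $|\ga|\to\infty$, we have $q^{(\ga)}\to q$ in $W^{k-2}$. Moreover, $S_\ga(q^{(\ga)})=S_\ga(q)=o(\eps)$ by \eqref{Equation: Seminorm}, and $q^{(\ga)}_{\ga_i}-\eps z_i=q_{\ga_i}=o(\eps)$. Thus $q^{(\ga)}\in\mc U$ for large $|\ga|$. Since $k$ is arbitrarily large, $\mc U$ meets every neighborhood of $q$ in $C^\infty(\mbb T)$.\qed

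\subsection{Proof of Lemma \ref{Lemma: Inversion}}

By compactness and continuity, the hypothesis has the following consequence. For every triangle and every $z\in\mbb C^3$, there is $z'$ such that
\begin{align}
\label{Equation: Exact Range}
|z_i'|=|z_i|\quad(i=0,1,2)\qquad\text{and}\qquad L(q',z')=L(q,z).
\end{align}

\subsubsection{Moduli}

Since $d\geq2$, every nonzero $m\in\La$ equals $v_0-v_1$ for some triangle. Take $z_2=0$ and $|z_0|=|z_1|=1$, with phases chosen so that $L_0(q,z)=\ka_{01}|q_m|$. Since $|L_0(q',z')|\leq|\ka_{01}||q_m'|$, we get $|q_m'|\geq|q_m|$. But $\|q'\|_{\ga,0}=\|q\|_{\ga,0}$ for every primitive $\ga$. Therefore
\begin{align}
\label{Equation: Moduli}
|q'_m|=|q_m|,\qquad m\neq0.
\end{align}

\subsubsection{Triple products}

Write $u(m):=q_m/|q_m|$ and $u'(m):=q_m'/|q_m'|$. For any three non-collinear points $v=(v_0,v_1,v_2)$ of $\La$, put
\[b(v):=u(v_0-v_1)\,u(v_1-v_2)\,u(v_2-v_0),\]
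and define $b'(v)$ in the same way from $u'$. We claim that
\begin{align}
\label{Equation: Cosines}
b'(v)\in\{b(v),b(v)^{-1}\}.
\end{align}
By translation, we may assume that $v_0=0$. Let $c_{ij}:=\ka_{ij}\overline{z_i}\,q_{v_i-v_j}z_j$. Since $c_{ji}=-\overline{c_{ij}}$, we have
\[L_0(q,z)-L_2(q,z)=\Re\big(c_{01}+c_{12}-2c_{20}\big).\]
Choose the three moduli $|z_i|>0$ so that $|c_{01}|=|c_{12}|=|2c_{20}|=1$. Then
\[L_0(q,z)-L_2(q,z)=\cos\phi_1+\cos\phi_2+\cos\phi_3,\]
where $\phi_1,\phi_2,\phi_3$ are the arguments of $c_{01},c_{12},-2c_{20}$. As the phases of $z$ vary, these angles take all values such that, modulo $2\pi$,
\[\phi_1+\phi_2+\phi_3=\Psi:=\arg\big(-\ka_{01}\ka_{12}\ka_{20}\,b(v)\big).\]

Let $\psi\in[0,\pi]$ be the distance from $\Psi$ to $2\pi\mbb Z$. At a constrained critical point of the sum of cosines, the three sines are equal. So either the three angles coincide modulo $2\pi$, or two of the cosines cancel and the sum is at most $1$. Hence the maximum of the sum is $3\cos(\psi/3)\geq3/2$. Adding $\pi$ to each angle shows that its minimum is $-3\cos((\pi-\psi)/3)$.

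By \eqref{Equation: Moduli}, the same description applies to $q'$ with the same moduli $|z_i|$, and with the angle $\psi'$ defined from $b'(v)$. By \eqref{Equation: Exact Range}, every value of the sum for $q$ is also a value for $q'$. Comparing maxima gives $\psi'\leq\psi$, and comparing minima gives $\psi'\geq\psi$. So $\psi'=\psi$. Since the $\ka_{ij}$ are real, this proves \eqref{Equation: Cosines}.

\subsubsection{Signs}

Because $q$ has independent phases, $b(v)^2\neq1$. So there is a unique $\theta(v)\in\{-1,1\}$ with $b'(v)=b(v)^{\theta(v)}$, and it does not depend on the order of the vertices. We show that $\theta$ is constant.

Call four points of $\La$ \emph{good} if no three are collinear and they do not form a parallelogram. The six differences of such points are then distinct up to sign. Orient the four triples $v^1,\ldots,v^4$ among them as the faces of an abstract tetrahedron, so that each edge is traversed once in each direction. Since $u'(-m)=u'(m)^{-1}$,
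\[1=\prod_{l=1}^4b'(v^l)=\prod_{l=1}^4b(v^l)^{\theta(v^l)}.\]
In the last product, the phase of the edge shared by $v^l$ and $v^{l'}$ has exponent $\pm(\theta(v^l)-\theta(v^{l'}))$. By independence of the phases, $\theta$ takes the same value on all four faces.

Now let $\{x_1,x_2,x_3\}$ and $\{y_1,y_2,y_3\}$ be two non-collinear triples in $\La$. Since $\La$ is not a finite union of lines, we can successively choose $p_1,p_2,p_3\in\La$ so that
\[\{x_1,x_2,x_3,p_1\},\qquad\{x_2,x_3,p_1,p_2\},\qquad\{x_3,p_1,p_2,p_3\}\]
are good, and so that the same holds with $y$ in place of $x$. Both triples then have the same sign as $\{p_1,p_2,p_3\}$. Thus $\theta$ is constant.

Replacing $q'(x)$ by $q'(-x)$ if necessary, we may assume that $\theta=1$. Put $\rho(m):=u'(m)/u(m)$ for $m\neq0$, and $\rho(0):=1$. Then $\rho(-m)=\rho(m)^{-1}$, and $b'=b$ says that $\rho(m+w)=\rho(m)\rho(w)$ whenever $m$ and $w$ are linearly independent. If $m$, $w$ and $m+w$ are nonzero and lie on a line through the origin, choose $y\in\La$ off that line. Then
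\[\rho(m+w)\rho(y)=\rho(m+w+y)=\rho(m)\rho(w+y)=\rho(m)\rho(w)\rho(y).\]
So $\rho$ is a character of $\La$, that is, $\rho(m)=\ee^{\ii m\cdot x_0}$ for some $x_0\in\mbb T$. Together with \eqref{Equation: Moduli} and $q_0'=q_0$, this gives $q'(x)=q(x_0+x)$.\qed

\end{document}
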